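# The Jörgens–Calabi–Pogorelov theorem fails for every Hessian equation except Monge–Ampère

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $2\le k<n$ we construct a smooth, admissible, non-quadratic entire solution of $\sigma_k(D^2u)=1$ on $\mathbb R^n$ with polynomial growth. Warren's examples required $2k\le n+1$ and grow exponentially. It follows that the Jörgens–Calabi–Pogorelov theorem, and its exterior version due to Caffarelli and Li, hold for admissible solutions if and only if $k=n$. The construction also covers the Hessian quotient equations with $k<n$ and the special Lagrangian equation at the critical phase.

## 1. Introduction

Let $\sigma_k(M)$ be the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix $M$, with $\sigma_0=1$. Let $\Gamma_k=\{M:\sigma_1(M),\dots,\sigma_k(M)>0\}$. A function $u$ is *$k$-admissible* if $D^2u\in\Gamma_k$ everywhere.

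Bao–Li–Li [BLL] and Li–Xiao [LX] solve the exterior Dirichlet problem for
$$\sigma_k(D^2u)=1\tag{1.1}$$
with a prescribed quadratic polynomial at infinity. For $k=n\ge3$ this prescription loses nothing. Entire convex solutions are quadratic, by the theorem of Jörgens, Calabi and Pogorelov, and exterior solutions are asymptotic to quadratics, by Caffarelli–Li [CL]. The underlying question is for which $k$ the equation itself forces quadratic behaviour.

### Previous results

For $k<n$, entire admissible solutions of (1.1) are known to be quadratic under each of the following extra hypotheses.

* **Convexity.** This is due to Chang–Yuan [CY] for $k=2$ and Zhou–Zhu [ZZ] for $k\ge3$.
* **Semiconvexity, when $k=2$.** This is due to Shankar–Yuan [SY].
* **A lower bound $u\ge b|x|^2-B$ with $b>0$.** This is due to Hu–Jiao [HJ], after work beginning with Bao–Chen–Guan–Ji [BCGJ].

In the other direction, Warren [W] found non-quadratic entire admissible solutions when $2k\le n+1$. They grow exponentially. To my knowledge two questions remained open.

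1. Are all entire admissible solutions quadratic when $(n+1)/2<k<n$? The first case is $\sigma_3$ on $\mathbb R^4$.
2. For some $2\le k<n$, are all entire admissible solutions of polynomial growth quadratic? The first case is $\sigma_2$ on $\mathbb R^3$.

### New results

Both answers are negative in every case.

**Theorem 1.** *Let $0\le l<k<n$ and $k\geq2$. There is a smooth $k$-admissible solution of $\sigma_k(D^2u)/\sigma_l(D^2u)=1$ on $\mathbb R^n$ such that, for some $\beta=\beta(k)>3$, some $c,C>0$ and all large $R$,*
$$cR^\beta\le\sup_{B_R}|u|\le CR^\beta,\qquad \sup_{B_R}|D^2u|\le CR^{\beta-2}.$$

For $k=1$, harmonic polynomials provide counterexamples. So Theorem 1, with the classical results for $k=n$, gives a complete answer.

**Corollary 2.** *For $n\ge3$ and $1\le k\le n$, the following are equivalent.*

1. *$k=n$.*
2. *Every smooth entire admissible solution of (1.1) is quadratic.*
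3. *Every such solution of polynomial growth is quadratic.*
4. *Every smooth admissible solution of (1.1) outside a ball differs from a quadratic polynomial by $O(1)$ at infinity.*

The restriction $k<n$ is also sharp for quotients, by the Liouville theorem for $\sigma_n/\sigma_l=1$ in the preprint [Q].

The method also applies to the special Lagrangian equation at the critical phase,
$$\sum_{i=1}^n\arctan\lambda_i(D^2u)=\frac{(n-2)\pi}2.\tag{1.2}$$
Above this phase all entire solutions are quadratic, by Yuan [Y]. Nonpolynomial entire solutions of (1.2) were constructed in [W] for $n=3$ and in the preprint [SL] for $n\ge4$. What the next theorem adds, to my knowledge even for $n=3$, is the control of growth.

**Theorem 3.** *For every $n\ge3$, equation (1.2) has a smooth non-quadratic entire solution of polynomial growth. Its gradient graph in $\mathbb R^{2n}$ has Euclidean volume growth.*

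Our solutions are neither semiconvex nor bounded below. We do not determine the least growth rate of a non-quadratic solution.

### Outline

It suffices to treat $k=n-1$. At superquadratic growth, all the equations above then degenerate to $\sigma_{n-1}=0$. It is classical that the Legendre transform turns this equation into Laplace's equation wherever the Hessian is invertible.

We construct a homogeneous solution $U$ whose gradient is a branched cover, mapping the positive orthant onto its exterior. The inverse of $DU$ is harmonic on a polyhedral cone. The difficulty is admissibility, which is not visible on the harmonic side. We therefore start from a nonlinear Dirichlet problem, where admissibility is automatic, and recover the harmonic inverse by a degree argument (§§3–4).

The linearized equation degenerates on the branch set. We control that set with harmonic functions of the gradient. This gives estimates at all scales and an entire solution asymptotic to $U$ (§§5–7).

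Besides standard elliptic theory [GT] and degree theory for Lipschitz maps [FG], we use Savin's small perturbation theorem [S], stated in §5.

## 2. A class of equations

From now on $n\ge3$ and $\Gamma=\Gamma_{n-1}$. Eigenvalues are ordered $\lambda_1\ge\dots\ge\lambda_n$. We write $A\cdot B=\operatorname{tr}(AB)$ and $T(M)=D\sigma_{n-1}(M)$.

Recall that $\Gamma$ is a convex cone and is the component of $\{\sigma_{n-1}>0\}$ containing $I$. Moreover,
$$\lambda_{n-1}+\lambda_n\ge0\quad\text{and}\quad |M|\le\operatorname{tr}M\qquad\text{for }M\in\overline\Gamma.\tag{2.1}$$

**Lemma 2.1.**

*(a) $M\in\overline\Gamma$ if and only if either $M\ge0$, or $\lambda_{n-1}>0>\lambda_n$ and $\operatorname{tr}M^{-1}\le0$. Such an $M$ lies in $\partial\Gamma$ exactly when $\operatorname{rank}M\le n-2$ in the first case, and when $\operatorname{tr}M^{-1}=0$ in the second. In particular, $\det M\le0$ on $\partial\Gamma$.*

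*(b) Let $H$ be symmetric and trace-free, and let $|\tau||M||H|<1$. Put*
$$M_\tau=(I-\tau MH)^{-1}M=M+\tau MHM+O(\tau^2).$$
*If $M\in\overline\Gamma$, then $M_\tau\in\overline\Gamma$. If $M\in\partial\Gamma$, then $M_\tau\in\partial\Gamma$.*

*Proof.* For invertible $M$ we have $\sigma_{n-1}(M)=\det M\operatorname{tr}M^{-1}$. With (2.1), this gives necessity in (a). For sufficiency, note that when $\lambda_{n-1}>0$, raising $\lambda_n$ strictly increases $\sigma_{n-1}$ and leads into the positive cone. Finally, $\partial\Gamma=\overline\Gamma\cap\{\sigma_{n-1}=0\}$.

In (b), $M_\tau$ is symmetric, continuous in $\tau$ and of constant rank. So it has the same signature as $M$. If $M$ is invertible, then $M_\tau^{-1}=M^{-1}-\tau H$. Now apply (a). ∎

Throughout, $\mathcal K$ is a closed convex set of symmetric matrices, invariant under orthogonal conjugation, with the following properties.

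* **(K1)** $\overline\Gamma+\kappa I\subset\mathcal K\subset\Gamma$ for some $\kappa>0$.
* **(K2)** $\partial\mathcal K$ is smooth and its inward normals are positive definite.
* **(K3)** Some polynomial $\sigma_{n-1}+\sum_{j\le n-2}c_j\sigma_j$ vanishes on $\partial\mathcal K$.

Theorems 1 and 3 will follow from one statement.

**Theorem 4.** *For each $n\ge3$ there are $\beta>3$ and a function $U\in C^{1,1}_{\rm loc}(\mathbb R^n)$, homogeneous of degree $\beta$ and with $DU\neq0$ away from the origin, such that the following holds. For every $\mathcal K$ as above there is $u\in C^\infty(\mathbb R^n)$ with*
$$D^2u\in\partial\mathcal K,\qquad |u-U|\le C(1+|x|^2),\qquad |D^2u|\le C(1+|x|)^{\beta-2}.$$

**Lemma 2.2.** *The sets*
$$\mathcal K_l=\{M\in\Gamma:\sigma_{n-1}\ge\sigma_l\}\quad(0\le l\le n-2),\qquad \mathcal K_{SL}=\Big\{\sum\arctan\lambda_i\ge\tfrac{(n-2)\pi}2\Big\}$$
*satisfy these hypotheses.*

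*Proof.* The function $q=(\sigma_{n-1}/\sigma_l)^{1/(n-1-l)}$ is well known to be concave, elliptic and homogeneous of degree one on $\Gamma$, and to tend to zero on $\partial\Gamma$. Hence $q(M+\kappa I)\ge\kappa q(I)$ for $M\in\overline\Gamma$. This settles $\mathcal K_l$.

The set $\mathcal K_{SL}$ is convex by [Y], and (K2) is clear. Its defining inequality is $\sum\operatorname{arccot}\lambda_i\le\pi$, with $\operatorname{arccot}$ valued in $(0,\pi)$. On its boundary, $\operatorname{Im}\prod(\lambda_j+\sqrt{-1})=\sigma_{n-1}-\sigma_{n-3}+\cdots$ vanishes. This is (K3).

Let $M\in\mathcal K_{SL}$. Then $\lambda_{n-1}>0$. If $\lambda_n<0$, then $\sum_{i<n}\arctan(1/\lambda_i)\le\arctan(1/|\lambda_n|)$, and strict subadditivity of $\arctan$ gives $\operatorname{tr}M^{-1}<0$. Thus $\mathcal K_{SL}\subset\Gamma$.

Finally let $M\in\overline\Gamma$, $\kappa=n-1$ and $t=-\lambda_n$. We need
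$$\sum_{i<n}\operatorname{arccot}(\lambda_i+\kappa)\le\operatorname{arccot}(t-\kappa).$$
If $t\le\kappa$, the left side is at most $1$ and the right side is at least $\pi/2$. If $t>\kappa$, the left side is at most $\sum_{i<n}1/\lambda_i\le1/t$. The right side is at least $1/t$, because $\operatorname{arccot}s\ge1/(1+s)$ for $s\ge0$. ∎

### The operators

Define
$$F_\eta(M)=\max\{t:M-tI\in\eta\mathcal K\}\quad(\eta>0),\qquad F_0(M)=\max\{t:M-tI\in\overline\Gamma\}.$$
Convexity and (K1) give $\mathcal K+\overline\Gamma\subset\mathcal K$. So these operators are concave, nondecreasing and orthogonally invariant, and their zero sets are $\partial(\eta\mathcal K)$ and $\partial\Gamma$. Also,
$$F_\eta(M+tI)=F_\eta(M)+t,\qquad F_0-\kappa\eta\le F_\eta\le F_0.\tag{2.2}$$
For $\eta>0$, (K2) shows that $F_\eta$ is smooth and that $DF_\eta$ is positive definite with trace one.

By (K3),
$$F_\eta(M)=0\quad\Longrightarrow\quad\sigma_{n-1}(M)+\sum_{j\le n-2}c_j\eta^{n-1-j}\sigma_j(M)=0.\tag{2.3}$$
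If $M_0\in\partial\Gamma$ is invertible, then
$$T(M_0)=|\det M_0|\,M_0^{-2}>0.\tag{2.4}$$
By (2.2), (2.3) and the implicit function theorem, $F_\eta(M)$ is therefore smooth in $(\eta,M)$ near $(0,M_0)$, for $\eta\ge0$. Moreover, $DF_0(M_0)$ is a positive multiple of $T(M_0)$.

**Comparison principle.** Let $\eta\ge0$, let $\Omega$ be bounded and open, and let $v,w\in C(\overline\Omega)\cap C^{1,1}_{\rm loc}(\Omega)$. If $F_\eta(D^2v)\ge0\ge F_\eta(D^2w)$ a.e., then $v-w$ attains its maximum on $\partial\Omega$.

Otherwise $v+\varepsilon|x|^2-w$ has an interior maximum for some $\varepsilon>0$. Jensen's lemma then gives $D^2w\ge D^2v+\varepsilon I$ on a set of positive measure, which is impossible.

## 3. A Dirichlet problem whose gradient turns an orthant inside out

Let $G$ be the group generated by permutations and sign changes of the coordinates. Put
$$Q=(0,\infty)^n,\qquad E=\mathbb R^n\setminus\overline Q,\qquad S=\bigcup_{i<j}\{x_i=x_j=0\},\qquad \varphi(x)=\sum_i x_i^4.$$

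**Lemma 3.1.** *For $0<\delta\le1$ the problem*
$$F_\delta(D^2u_\delta)=0\ \text{ in }B_1,\qquad u_\delta=\varphi\ \text{ on }\partial B_1$$
*has a unique solution $u_\delta\in C^\infty(\overline B_1)$. It satisfies $\|u_\delta\|_{C^2(\overline B_1)}\le C$, with $C$ independent of $\delta$.*

*Proof.* The estimate follows the method of Krylov and Ivochkina–Trudinger–Wang [ITW], which is short on a ball. Let $u$ be a smooth solution with boundary data $t\varphi$, where $0\le t\le1$. The barriers $t\varphi\pm C(1-|x|^2)$ bound $u$, and bound $Du$ on $\partial B_1$.

Let $L=DF_\delta(D^2u)\cdot D^2$, so that $L|x|^2=2$. Let $Z$ generate the unit-speed rotation of an arbitrary 2-plane through the origin, and let $z=x\cdot Du-2u$. The symmetries and the concavity of the equation give
$$Lz=0,\qquad L(Zu)=0,\qquad L(Z^2u)\ge0,\qquad L(\Delta u)\ge0.$$
By the maximum principle,
$$|Zu-tZ\varphi|\le C(1-|x|^2),\qquad Z^2u\le tZ^2\varphi+C(1-|x|^2).$$
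Take radial derivatives at the boundary, and note that $Z$ commutes with $x\cdot D$. We get $|Zz|\le C$ and $Z^2z\ge-C$ on $\partial B_1$.

Fix $x_0\in\partial B_1$, and let $b$ be the tangential gradient of $z$ there. Every great circle is an orbit of some $Z$. Hence, on $\partial B_1$,
$$z(x)\ge z(x_0)+b\cdot(x-x_0)-C(1-x\cdot x_0).$$
The right side is affine, so the inequality holds throughout $B_1$, with equality at $x_0$. Thus $z_r(x_0)\le C$, which gives $u_{rr}(x_0)\le C$.

It follows that $\Delta u\le C$ on $\partial B_1$, and hence in $B_1$. By (2.1), $|D^2u|\le C$.

For fixed $\delta$ the equation is now uniformly elliptic. Global $C^{2,\alpha}$ estimates for concave equations and the continuity method [GT, Ch. 17] give existence, starting from a radial quadratic at $t=0$. Uniqueness follows from comparison. ∎

Each $u_\delta$ is $G$-invariant. As $\delta\to0$, a subsequence converges in $C^1(\overline B_1)$ to a $G$-invariant function $V\in C^{1,1}(\overline B_1)$. It solves $F_0(D^2V)=0$ in the viscosity sense, hence a.e. By (2.2) and comparison,
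$$0\le V-u_\delta\le\kappa\delta\qquad(0<\delta\le1).\tag{3.1}$$

Put $f=DV$ and $d=(1,\dots,1)/\sqrt n$. By symmetry, $f_i=0$ on $\{x_i=0\}$.

**Lemma 3.2.**

*(a) If $x\in\partial Q\cap\overline B_1$, then $f(x)\in\overline Q$. If also $|x|=1$, then $f(x)\ne0$.*

*(b) $f(d)$ is a negative multiple of $d$.*

*Proof.* (a) Consider $x_j\partial_iu_\delta-x_i\partial_ju_\delta$ on $B_1\cap\{x_i>x_j>0\}$. It solves the linearized equation and vanishes on the two flat sides. On the sphere it equals $4x_ix_j(x_i^2-x_j^2)\ge0$. So it is nonnegative.

Now fix all variables except $x_i$ and $x_j$. The inequality just proved, together with symmetry, shows that on each circle centred at $x_i=x_j=0$, the function $V$ is largest on the axes. By (2.1), each $u_\delta$ is subharmonic on this slice, and hence so is $V$. Therefore the maximum over the circle is nondecreasing in the radius. This gives $f_j\ge0$ where $x_i=0$ and $x_j\ge0$.

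If also $|x|=1$, choose $j$ with $x_j>0$. Then $x$ is a boundary maximum point of a nonconstant subharmonic function on a disc. Hopf's lemma gives $f_j(x)>0$.

(b) Let $\alpha=(n-2)/(n-1)$. The Hessian of $|x|^\alpha$ lies in $\partial\Gamma$, by Lemma 2.1. So for $s>0$ the function
$$w(x)=\sum_{e\in Gd}|x-(1+s)e|^\alpha$$
has Hessian in $\overline\Gamma$ on $\overline B_1$. Since $\alpha<1$, we can fix $s$ so small that $w_r(d)<0$.

By symmetry, the tangential gradient of $w$ vanishes on the orbit $Gd$. On the sphere,
$$\varphi-\tfrac1n=\sum_i\big(x_i^2-\tfrac1n\big)^2\ge c\operatorname{dist}(x,Gd)^2.$$
Hence $V\ge\frac1n+c'(w-w(d))$ on $\partial B_1$ for some $c'>0$. By comparison the same holds in $B_1$. Equality holds at $d$, so $V_r(d)\le c'w_r(d)<0$. Finally, $f(d)$ is parallel to $d$ by symmetry. ∎

Define
$$\Phi(x)=x-2\big(\min_ix_i\big)(1,\dots,1).$$
This is a piecewise linear involution with Jacobian $-1$. It fixes $\partial Q$ and exchanges $Q$ and $E$.

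**Lemma 3.3.** *There is $\rho_0>0$ with the following properties.*

* *$|f|>\rho_0$ on $\partial B_1$.*
* *Almost every $p\in E\cap B_{\rho_0}$ has exactly one preimage $X(p)$ under $f$ in $Q\cap B_1$.*
* *Almost every $p\in Q\cap B_{\rho_0}$ has no preimage in $Q\cap B_1$.*

*Proof.* Let $f^t=(1-t)f+t\Phi$ for $0\le t\le1$. By Lemma 3.2(a), $f^t$ maps $\partial Q\cap\overline B_1$ into $\partial Q$. We claim that $f^t(x)\ne0$ for $x\in\overline Q\cap\partial B_1$.

If $x\in\partial Q$, then $f(x)$ and $\Phi(x)$ are nonzero vectors of $\overline Q$. If $x=d$, both are negative multiples of $d$. Otherwise $x\in Q$ and $x_i>x_j$ for some $i,j$, and then
$$x_jf_i-x_if_j=4x_ix_j(x_i^2-x_j^2)>0,\qquad x_j\Phi_i-x_i\Phi_j=2\big(\min_mx_m\big)(x_i-x_j)>0.$$
This proves the claim. By compactness, $|f^t|>\rho_0$ on $\overline Q\cap\partial B_1$ for some $\rho_0>0$.

By homotopy invariance, $\deg(f,Q\cap B_1,p)$ equals $-1$ for $p\in E\cap B_{\rho_0}$ and $0$ for $p\in Q\cap B_{\rho_0}$. The map $f$ is Lipschitz and $\det Df\le0$ a.e. So for almost every $p$, the degree is minus the number of preimages. ∎

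## 4. The homogeneous solution

**Proposition 4.1.** *There are $\beta>3$, $r_0\in(0,1)$, constants $C_*,C_1\ge1$, and a $G$-invariant function $U\in C^{1,1}_{\rm loc}(\mathbb R^n)$, homogeneous of degree $\beta$, with the following properties. Put*
$$V_r(x)=r^{-\beta}\big(V(rx)-V(0)\big)\quad(0<r\le1),\qquad V_0=U.$$

*(a) On $B_{r_0/r}\setminus S$ (on $\mathbb R^n\setminus S$ if $r=0$), the function $V_r$ is analytic, $D^2V_r$ is an invertible element of $\partial\Gamma$, and*
$$C_*^{-1}|x|^{\beta-1}\le|DV_r|\le C_*|x|^{\beta-1},\qquad |D^2V_r|\le\Delta V_r\le C_*|x|^{\beta-2}.\tag{4.1}$$

*(b) As $r\to0$, $V_r\to U$ in $C^1_{\rm loc}(\mathbb R^n)$ and in $C^\infty_{\rm loc}(\mathbb R^n\setminus S)$.*

*(c) Let $v$ be a $G$-invariant solution of $T(D^2U)\cdot D^2v=0$ in $B_1\setminus S$ with $0\le v\le1$. Then $|v-v_0|\le C_1|DU|$ for some constant $v_0\in[0,1]$.*

*Proof.*

**Step 1. The inverse $X$ is harmonic.** Write $M=D^2V$, $A=\operatorname{cof}M$ and $T=T(M)$. The matrices $A$ and $T$ are divergence-free in the sense of distributions, as one sees by mollifying $V$. Almost everywhere,
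$$AM=(\det M)I,\qquad TM=\sigma_{n-1}(M)I-A=-A.$$

Let $\Omega\subset B_1$ be open, and let $\zeta\in C_c^\infty(\mathbb R^n)$ have support disjoint from $f(\partial\Omega)$. Then
$$\int_\Omega x_i\det M\,(\Delta\zeta)(f)=\int_\Omega x_i\operatorname{div}\big(A\,D\zeta(f)\big)=-\int_\Omega A^{im}\zeta_m(f)=\int_\Omega T^{ij}\partial_j(\zeta\circ f)=0.\tag{4.2}$$

Take $\Omega=Q\cap B_1$ and $\zeta\in C_c^\infty(E\cap B_{\rho_0})$. By the area formula and Lemma 3.3, $\int_EX_i\Delta\zeta\,dp=0$. So after modification on a null set, $X$ is harmonic in $E\cap B_{\rho_0}$.

Next let $p^0\in B_{\rho_0}$ satisfy $p^0_j=0$ and $p^0_m>0$ for $m\ne j$. Near $p^0$ the set $E$ is $\{p_j<0\}$. Take $\Omega=B_1\cap\{x_m>0\text{ for }m\ne j\}$. Take $\zeta$ supported near $p^0$, odd in $p_j$ if $i=j$ and even in $p_j$ otherwise.

The first integrand in (4.2) is then even in $x_j$, so its integral over $Q\cap B_1$ vanishes. Again $\int_EX_i\Delta\zeta\,dp=0$. Thus $X_j$ extends harmonically across this face by odd reflection, and the other components extend by even reflection.

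**Step 2. The cone $\mathcal M$.** Take one copy of $\overline E$, called a *sheet*, for each diagonal sign matrix $e$. If $e$ and $e'$ differ only in the $j$-th entry, glue their sheets along $\partial Q\cap\{p_j=0\}$. Call the resulting metric cone $\mathcal M$. For $\xi=(e,p)\in\mathcal M$ put
$$\pi(\xi)=ep,\qquad y(\xi)=e\,\Phi(p),\qquad|\xi|=|p|,$$
and let $\mathcal B_\rho=\{|\xi|<\rho\}$.

The map $y$ is a piecewise linear bi-Lipschitz homeomorphism of $\mathcal M$ onto $\mathbb R^n$. It takes sheets to closed orthants. We use it to transfer $S$ and the action of $G$ to $\mathcal M$, where $G$ acts by isometries. Off $S$, the space $\mathcal M$ is a flat manifold and $\pi$ is a local isometry. We take derivatives in the coordinates $\pi$.

In the coordinates $y$, the Laplacian of $\mathcal M$ is a uniformly elliptic divergence-form operator with bounded coefficients. The set $S$ has codimension two, hence zero capacity. So bounded harmonic or subharmonic functions on $\mathcal B_\rho\setminus S$ are $H^1_{\rm loc}$ weak solutions or subsolutions on $\mathcal B_\rho$. The De Giorgi–Moser theory [GT, Ch. 8] applies to them.

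The link $\{|\xi|=1\}$ has discrete spectrum. Weak solutions on $\mathcal B_\rho$ therefore expand in terms $|\xi|^\gamma\psi$, where $\gamma\ge0$ and $\psi$ is an eigenfunction of the link with eigenvalue $\gamma(\gamma+n-2)$.

**Step 3. $X$ is a homeomorphism.** Set $X(e,p)=eX(p)$. By Steps 1 and 2, $X$ is a continuous harmonic map $\mathcal B_{\rho_0}\to\mathbb R^n$. By continuity,
$$f\circ X=\pi.\tag{4.3}$$

The component $X_i$ is odd in $y_i$ and nonnegative on $\{y_i>0\}$. It is not identically zero, so it is positive there by the strong maximum principle. Thus $X_i$ has the same sign as $y_i$.

Consequently, two points with the same image lie in a common sheet, and then they coincide by (4.3). By invariance of domain, $X$ is a homeomorphism onto a neighbourhood of $0$. It preserves $S$ and its complement.

Off $S$, the map $X$ is analytic. There $DX$ is invertible, because $f$ is Lipschitz and (4.3) holds. So near $0$ and off $S$, the function $V$ is analytic, with $D^2V\circ X=(DX)^{-1}$.

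**Step 4. The leading term.** Let $a(a+n-2)$, with $a>0$, be the first Dirichlet eigenvalue of the half $\{y_i>0\}$ of the link. It is simple and independent of $i$. Let $\psi_i$ be a positive eigenfunction, extended oddly.

Since $X_i>0$ on that half, its coefficient along $\psi_i$ is positive. The expansion and local boundedness give
$$X=X^0+O(|\xi|^{a'}),\qquad X_i^0=b_i|\xi|^a\psi_i,\qquad b_i>0,\quad a'>a.$$
Each $X_i^0$ has the sign of $y_i$. Hence $|X|$ is comparable to $|\xi|^a$ near the vertex. Put
$$\beta=1+1/a.$$
By (4.3), $|DV(x)|$ is comparable to $|x|^{\beta-1}$ near $0$.

We claim that $a<1/2$, that is, $\beta>3$. On $E$ consider
$$Y(p)=\Big(\sqrt{p_1^2+p_2^2}-p_2\Big)^{1/2}.$$
This function is in $H^1_{\rm loc}$, is homogeneous of degree $1/2$, and is harmonic where it is positive. It vanishes on the face $\partial Q\cap\{p_1=0\}$. On the face $\partial Q\cap\{p_2=0\}$, the outward normal of $E$ is $e_2$ and $Y\partial_2Y=-1/2$. On the other faces its normal derivative is zero.

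By Green's formula, the Rayleigh quotient of $Y$ on $E\cap\partial B_1$ is less than $\frac12(\frac12+n-2)$. Copying $Y$ to every sheet in $\{y_1\ge0\}$ gives a test function for the Dirichlet eigenvalue. This proves the claim.

**Step 5. The Hessian bound.** Let $X^r(\xi)=r^{-1}X(r^{1/a}\xi)$, so that $DV_r\circ X^r=\pi$. As $r\to0$, $X^r\to X^0$ locally uniformly, and smoothly off $S$.

For fixed $x$, the points $(X^r)^{-1}(x)$ exist for small $r$ and stay bounded. Hence $X^0$ is onto $\mathbb R^n$. By Sard's theorem, the analytic function $\det DX^0$ is not identically zero on the connected set $E$. So it is nonzero a.e. on $\mathcal M$.

We record an identity. If $W$ is smooth and $D^2W\in\partial\Gamma$ is invertible, then (2.4) and the differentiated equation give, for every $C^2$ function $h$,
$$T(D^2W)\cdot D^2(h\circ DW)=|\det D^2W|\,(\Delta h)\circ DW.\tag{4.4}$$
Concavity of $F_0$ also gives $T(D^2W)\cdot D^2(\Delta W)\ge0$.

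It follows that, for small $r$,
$$g_r=\Delta V_r\circ X^r=\operatorname{tr}(DX^r)^{-1}$$
is subharmonic on $\mathcal B_2\setminus S$. It is nonnegative, and it is bounded because $V\in C^{1,1}$. So it is a weak subsolution on $\mathcal B_2$.

Let $m(r)=\sup_{\mathcal B_1\setminus S}g_r$. Local boundedness and scaling give
$$m(r)\le C_0\int_{\mathcal B_2}g_r,\qquad \sup_{\mathcal B_2\setminus S}g_r=2^{1-a}m(2^ar).$$
Choose a compact set $K\subset\mathcal B_2\setminus S$ on which $\det DX^0\ne0$, with $|\mathcal B_2\setminus K|\le1/(4C_0)$. The functions $g_r$ converge uniformly on $K$. Hence, for all small $r$,
$$m(r)\le C+\tfrac12m(2^ar).$$
By iteration, $m$ is bounded as $r\to0$. Equivalently, $\Delta V\le C|x|^{\beta-2}$ near $0$. This proves (a) for $r>0$.

**Step 6. The limit.** The functions $V_r$ are now bounded in $C^{1,1}_{\rm loc}$ as $r\to0$. Any limit $U$ satisfies $U(0)=0$ and $DU\circ X^0=\pi$. Since $X^0$ is onto, the limit is unique, and hence homogeneous of degree $\beta$.

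As in Step 3, $X^0$ is a homeomorphism and $DX^0$ is invertible off $S$. The inverse function theorem gives smooth convergence $V_r\to U$ off $S$. This proves (b), and (a) for $r=0$.

**Step 7. Proof of (c).** By (4.4), $\hat v=v\circ X^0$ is bounded, $G$-invariant and harmonic on a fixed ball $\mathcal B_{\rho_1}$. We claim that every nonconstant $G$-invariant homogeneous harmonic function $w$ on $\mathcal M$ has degree $\gamma\ge1$.

A fundamental domain for $G$ in $\mathcal M$ is the **convex** cone
$$\mathcal C=\{p_1\ge\dots\ge p_n,\ p_n\le0\}.$$
The measure $d\mu=e^{-|p|^2/2}dp$, restricted to a convex set, satisfies the Poincaré inequality with constant one [BL]. The function $w$ has mean zero, being orthogonal to constants on the link. Integrating by parts on $\mathcal M$ and using invariance, we get
$$\int_{\mathcal C}w^2\,d\mu\le\int_{\mathcal C}|\nabla w|^2\,d\mu=\int_{\mathcal C}w\,(p\cdot\nabla w)\,d\mu=\gamma\int_{\mathcal C}w^2\,d\mu.$$
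This proves the claim.

The expansion of $\hat v$ and local boundedness now give $|\hat v(\xi)-\hat v(0)|\le C|\xi|$. Since $|\xi|=|DU(X^0(\xi))|$, this is (c) where $|DU|<\rho_1$. Elsewhere (c) holds once $C_1\ge1/\rho_1$. ∎

By comparison, $V$ does not depend on $\mathcal K$. Hence neither do $U$ and $\beta$.

## 5. Three tools

We use the following case of Savin's theorem [S, Theorem 1.1].

> Let $F$ be continuous and nondecreasing on symmetric matrices, with $F(0)=0$. Suppose $F$ is $C^2$ and uniformly elliptic on $\{|M|\le s_0\}$. Then there is $\varepsilon>0$ such that every viscosity solution of $F(D^2v)=0$ in $B_1$ with $|v|\le\varepsilon$ satisfies $\|v\|_{C^{2,1/2}(B_{1/2})}\le s_0$. The number $\varepsilon$ depends only on $n$, $s_0$, and the ellipticity constants and $C^2$ norm of $F$ on that set.

**Lemma 5.1.** *Let $W$ be smooth on an open set, with $D^2W\in\partial\Gamma$ invertible. Let $u_j$ be smooth solutions of $F_{\eta_j}(D^2u_j)=0$, where $\eta_j\to0$. If $u_j\to W$ locally uniformly, then $u_j\to W$ in $C^2_{\rm loc}$.*

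*Proof.* Fix $x_0$. Put $M_0=D^2W(x_0)$ and $M_j=M_0-F_{\eta_j}(M_0)I$, so that $M_j\to M_0$. By §2, the operators $F_{\eta_j}(M_j+\cdot)$ satisfy Savin's hypotheses uniformly for large $j$.

Let $q_j$ be the second-order Taylor polynomial of $W$ at $x_0$, with its Hessian replaced by $M_j$. On $B_1$,
$$s^{-2}\,|(u_j-q_j)(x_0+s\,\cdot)|\le Cs+o(1)\qquad(j\to\infty).$$
For small fixed $s$, Savin's theorem gives uniform $C^{2,1/2}$ bounds near $x_0$. ∎

The next two lemmas deal with the branch set $S$.

**Lemma 5.2.** *Given $\rho,\varepsilon>0$, there is a harmonic polynomial $h$ with*
$$h>0\ \text{ on }\overline B_\rho,\qquad h>1\ \text{ on }S\cap\partial B_\rho,\qquad h<\varepsilon\ \text{ on }\overline B_{\rho/2}.$$

*Proof.* The set $S\cap\partial B_\rho$ is compact and has surface measure zero. Take the Poisson integral of a positive continuous function that equals $2$ on this set and has small integral. Then approximate it uniformly by harmonic polynomials. ∎

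**Lemma 5.3.** *Let $W\in C^{1,1}(\overline B_1)$ solve $F_0(D^2W)=0$ a.e., and let $h$ be a harmonic polynomial. For $|\tau|\le\tau_0$ there is $W^\tau\in C^{1,1}(B_{3/4})$ with*
$$F_0(D^2W^\tau)=0\ \text{ a.e.},\qquad|W^\tau-W-\tau h(DW)|\le C\tau^2.$$
*Here $\tau_0$ and $C$ depend only on $h$ and a bound for $\|W\|_{C^{1,1}}$.*

*Proof.* Write $p=DW(z)$. For small $\tau$, the map $z\mapsto x=z-\tau Dh(p)$ is bi-Lipschitz and its image contains $B_{3/4}$. Define
$$W^\tau(x)=W(z)+p\cdot(x-z)+\tau h(p).$$
Differentiating gives $DW^\tau(x)=p$. Differentiating again gives, almost everywhere,
$$D^2W^\tau(x)=(I-\tau MH)^{-1}M,\qquad M=D^2W(z),\quad H=D^2h(p).$$
This matrix lies in $\partial\Gamma$ by Lemma 2.1(b). The estimate follows from $|x-z|\le C|\tau|$. ∎

## 6. Estimates at all scales

For $0<\delta,r\le1$ put
$$u_{\delta,r}(x)=r^{-\beta}\big(u_\delta(rx)-u_\delta(0)\big).$$
This function solves $F_\eta(D^2u_{\delta,r})=0$ with $\eta=\delta r^{2-\beta}$. We control it as long as $\eta$ is small.

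We will use that $DW(S)\subset S$ for every $G$-invariant $C^1$ function $W$.

**Lemma 6.1.** *There are $\theta\in(0,1/2)$ and $\varepsilon_0\in(0,r_0)$ with the following property. Let $0<r,\varepsilon\le\varepsilon_0$ and $0<\eta\le\varepsilon_0\varepsilon$. If $u$ is a smooth $G$-invariant solution of $F_\eta(D^2u)=0$ in $B_1$, then*
$$\operatorname*{osc}_{B_1}(u-V_r)\le\varepsilon\quad\Longrightarrow\quad\operatorname*{osc}_{B_\theta}(u-V_r)\le\theta^2\varepsilon.$$

*Proof.* Put $\rho=2C_*\theta^{\beta-1}$ and $\Omega=\{|DU|<\rho\}$. Then $|DU|\le\rho/2$ on $B_\theta$. Since $\beta>3$, we can fix $\theta$ so small that
$$\Omega\subset B_{1/2},\qquad2(C_1+3)\rho\le\theta^2.$$

Suppose no $\varepsilon_0$ works. Then there are counterexamples $u_j$ with $r_j\to0$, $\varepsilon_j\to0$ and $\eta_j/\varepsilon_j\to0$. Put $W_j=V_{r_j}$ and $v_j=(u_j-W_j)/\varepsilon_j$. After adding constants to $u_j$, we may assume $0\le v_j\le1$.

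*Away from $S$.* By Proposition 4.1(b) and Lemma 5.1, both $u_j$ and $W_j$ converge to $U$ in $C^2_{\rm loc}(B_1\setminus S)$. Subtracting their equations in the form (2.3) gives
$$A_j\cdot D^2v_j=O(\eta_j/\varepsilon_j),\qquad A_j\to T(D^2U)>0,$$
locally uniformly off $S$.

By interior $W^{2,q}$ estimates, a subsequence of $v_j$ converges locally uniformly off $S$ to a function $v$ as in Proposition 4.1(c). In particular, $|v-v_0|\le C_1\rho$ on $\partial\Omega\setminus S$.

*Across $S$.* Take $h$ from Lemma 5.2, with $h<\rho$ on $\overline B_{\rho/2}$. The set $\{x\in\partial\Omega:h(DU(x))\le1\}$ is compact and disjoint from $S$. Also $|v_j-v_0|\le1$ everywhere. Hence, for large $j$,
$$|v_j-v_0|\le(C_1+1)\rho+h(DU)\qquad\text{on }\partial\Omega.\tag{6.1}$$

Let $W_j^{\pm\varepsilon_j}$ be given by Lemma 5.3. Apply comparison for $F_0$ and for $F_{\eta_j}$, using (2.2). It shows that the two functions
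$$u_j-W_j^{\varepsilon_j}\qquad\text{and}\qquad W_j^{-\varepsilon_j}+\tfrac12\kappa\eta_j|x|^2-u_j$$
attain their maxima over $\overline\Omega$ on $\partial\Omega$. After division by $\varepsilon_j$, they equal $v_j-h(DU)+o(1)$ and $-v_j-h(DU)+o(1)$, uniformly on $\overline\Omega$.

So (6.1) holds throughout $\Omega$, up to an error $o(1)$. Therefore $|v_j-v_0|\le(C_1+3)\rho$ on $B_\theta$ for large $j$. This gives $\operatorname{osc}_{B_\theta}v_j\le\theta^2$, a contradiction. ∎

**Proposition 6.2.** *There are $C,\eta_1>0$ such that, whenever $0<r\le1$ and $\delta r^{2-\beta}\le\eta_1$,*
$$\sup_{B_1}|u_{\delta,r}-V_r|\le C\delta r^{2-\beta}.$$

*Proof.* Let $\omega(r)=\operatorname{osc}_{B_r}(u_\delta-V)$. Put $K=\max(\kappa\varepsilon_0^{-2},\varepsilon_0^{-1})$ and $\eta_1=\varepsilon_0/K$. By (3.1), $\omega(r)\le K\delta r^2$ for $\varepsilon_0\le r\le1$.

Suppose $r\le\varepsilon_0$, $\eta=\delta r^{2-\beta}\le\eta_1$ and $\omega(r)\le K\delta r^2$. Lemma 6.1, applied to $u_{\delta,r}$ with $\varepsilon=K\eta$, gives $\omega(\theta r)\le K\delta(\theta r)^2$.

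Iterating from $r=\varepsilon_0$, we obtain $\omega(r)\le K\theta^{-2}\delta r^2$ whenever $\delta r^{2-\beta}\le\eta_1$. Since $u_{\delta,r}-V_r$ vanishes at $0$, the proposition follows. ∎

**Proposition 6.3.** *There are $N>0$ and $\eta_2\in(0,\eta_1]$ such that, whenever $0<r\le1$ and $\delta r^{2-\beta}\le\eta_2$,*
$$\mathcal H_\delta(r):=\sup_{B_1}\Delta u_{\delta,r}\le N.$$

*Proof.* Put $\rho=2C_*$, and fix $\Lambda>2$ with $C_*^{-1}(\Lambda/2)^{\beta-1}>\rho$. By Lemma 3.1 we can choose $N>2C_*\Lambda^{\beta-2}$ such that $\mathcal H_\delta(r)<N$ for all $\delta\le1$ and all $r\in[r_0/\Lambda,1]$.

Suppose no $\eta_2$ works. Then there are $\delta_j,r_j$ with $\eta_j=\delta_jr_j^{2-\beta}\to0$ and $\mathcal H_{\delta_j}(r_j)\ge N$. Increasing $r_j$ only decreases $\eta_j$. So we may take $r_j$ to be the largest radius with $\mathcal H_{\delta_j}(r_j)\ge N$. Then $r_j<r_0/\Lambda$, and $w_j=u_{\delta_j,r_j}$ satisfies
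$$\sup_{B_1}\Delta w_j=N,\qquad|D^2w_j|\le\Delta w_j\le N':=\Lambda^{\beta-2}N\quad\text{in }B_\Lambda.\tag{6.2}$$

Pass to a subsequence with $r_j\to r_\infty\ge0$, and put $W=V_{r_\infty}$. Proposition 6.2 at radius $\Lambda r_j$ shows that $w_j\to W$ uniformly on $B_\Lambda$. The convergence holds in $C^1$ by (6.2), and in $C^2_{\rm loc}(B_\Lambda\setminus S)$ by Lemma 5.1.

By (4.1), the set $\Omega=\{x\in B_\Lambda:|DW|<\rho\}$ lies in $B_{\Lambda/2}$, and $|DW|\le\rho/2$ on $B_1$. Take $h$ from Lemma 5.2 with $N'h<N/4$ on $\overline B_{\rho/2}$, and put
$$z_j=\Delta w_j-N'h(Dw_j).$$

*Boundary values of $z_j$.* On the part of $\partial\Omega$ where $h(DW)>1$, we have $z_j\le o(1)$. The rest of $\partial\Omega$ is compact and disjoint from $S$, so there $z_j\le\Delta W+o(1)$. Hence
$$z_j\le N/2+o(1)\qquad\text{on }\partial\Omega.\tag{6.3}$$

*The function $z_j$ is almost a subsolution.* At a point of $\Omega$ write $M=D^2w_j$, $A=DF_{\eta_j}(M)$ and $H=D^2h(Dw_j)$. Let $L_j=A\cdot D^2$. Then
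$$L_j(\Delta w_j)\ge0,\qquad L_j\big(h(Dw_j)\big)=A\cdot(MHM).$$
The matrices $M$ and $H$ are bounded uniformly in $j$. For small $\tau>0$, Lemma 2.1(b) gives $M_{-\tau}\in\overline\Gamma$. By (2.2) and concavity,
$$-\kappa\eta_j\le F_{\eta_j}(M_{-\tau})\le A\cdot(M_{-\tau}-M)\le-\tau A\cdot(MHM)+C\tau^2.$$
Taking $\tau=\sqrt{\eta_j}$ gives $A\cdot(MHM)\le C\sqrt{\eta_j}$. Hence $L_jz_j\ge-C\sqrt{\eta_j}$.

Since $L_j|x|^2=2$, the maximum principle extends (6.3) to all of $\Omega$. Therefore $\Delta w_j\le3N/4+o(1)$ on $B_1$. This contradicts (6.2). ∎

## 7. Proofs of the theorems

**Proof of Theorem 4.** Put $r(\delta)=\delta^{1/(\beta-2)}$ and $w_\delta=u_{\delta,r(\delta)}$. Then $F_1(D^2w_\delta)=0$ in $B_{1/r(\delta)}$.

Let $R_0=\eta_2^{-1/(\beta-2)}$ and $R_0\le R\le1/r(\delta)$. Apply Propositions 6.2 and 6.3 at the radius $Rr(\delta)$, where $\eta=R^{2-\beta}\le\eta_2$. After rescaling they give
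$$\sup_{B_R}|w_\delta-V_{r(\delta)}|\le CR^2,\qquad\sup_{B_R}|D^2w_\delta|\le NR^{\beta-2}.$$

On each fixed ball the concave equation $F_1=0$ is thus uniformly elliptic, independently of $\delta$. By the Evans–Krylov and Schauder estimates, a subsequence of $w_\delta$ converges in $C^\infty_{\rm loc}(\mathbb R^n)$ as $\delta\to0$. The limit $u$ satisfies $D^2u\in\partial\mathcal K$. Since $V_{r(\delta)}\to U$, it obeys the stated bounds. ∎

**Proof of Theorem 1.** Apply Theorem 4 in dimension $k+1\ge3$, with $\mathcal K=\mathcal K_l$. This gives a $k$-admissible solution of $\sigma_k/\sigma_l=1$ on $\mathbb R^{k+1}$. The growth bounds hold because $U\not\equiv0$ is homogeneous of degree $\beta>3$.

Now regard $u$ as a function on $\mathbb R^n$ that is independent of the remaining variables. This leaves $\sigma_1(D^2u),\dots,\sigma_k(D^2u)$ unchanged. ∎

**Proof of Theorem 3.** Apply Theorem 4 with $\mathcal K=\mathcal K_{SL}$. It remains to bound the volume.

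Interpolating between the bounds for $u-U$ and its Hessian gives $|Du-DU|\le C(1+|x|)^{\beta/2}$. Since $\beta/2<\beta-1$, we have $|Du|\ge c|x|^{\beta-1}$ for large $|x|$.

So for $R\ge1$, the part of the gradient graph in the ball of radius $R$ in $\mathbb R^{2n}$ lies over $B_s$, where $s=CR^{1/(\beta-1)}$. Its volume is at most
$$\int_{B_s}\sqrt{\det\big(I+(D^2u)^2\big)}\,dx\le Cs^{\,n+n(\beta-2)}\le CR^n.\qquad∎$$
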